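# Approximation Schemes for Vertex-Weighted Steiner Tree in Planar, Minor-Free and Unit Disk Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic efficient polynomial-time approximation scheme (EPTAS) for Steiner tree with arbitrary nonnegative vertex weights in planar graphs, in graphs excluding any fixed minor, and in unit disk graphs. In each class only constant-factor approximations were known. The main step is a light spanner: a vertex set of weight $f(\varepsilon)\cdot\mathrm{OPT}$ that contains a $(1+\varepsilon)$-approximate solution.

## 1. Introduction

In *vertex-weighted Steiner tree* we are given a connected graph $G=(V,E)$, weights $w:V\to\mathbb Z_{\ge0}$, and terminals $R\subseteq V$. A *solution* is a set $O\supseteq R$ with $G[O]$ connected. We minimize $w(O\setminus R)$, and so assume $w=0$ on $R$. Edge weights are a special case, by subdividing edges. In general graphs the problem is as hard to approximate as Set Cover.

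Bhore, Carmi, Kolay and Zehavi [4] studied the case of minimizing the number of Steiner vertices in a unit disk graph. They proved it NP-hard and gave exact parameterized algorithms. We show that it has an approximation scheme, even with arbitrary weights, and that the same holds in planar and minor-free graphs.

### Previous results

**Vertex weights in planar and minor-free graphs.** Demaine, Hajiaghayi and Klein [11] gave a 6-approximation in planar graphs and a constant factor in minor-free graphs. The best planar ratio we know of is 2.4, due to Berman and Yaroslavtsev [3]. A PTAS was known for the special weights arising from map graphs [8].

**Edge weights.** Borradaile, Klein and Mathieu [6] gave a light spanner and an EPTAS in planar graphs. In minor-free graphs, Cohen-Addad [10] gave a quasi-polynomial scheme. Very recently Le [16] gave a randomized PTAS by embedding into treewidth $O(\log n/\varepsilon)$. Its exponent grows with $1/\varepsilon$, and, as Le notes, no light Steiner spanner was known in minor-free graphs.

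**Unit disk graphs.** With vertex weights, constant factors were known [19, 20], as was a PTAS for "$c$-local" terminal sets [17]. Kisfaludi-Bak and Marx [14] recently gave an EPTAS for minimizing the total size of the tree, terminals included. That guarantee does not approximate the number of Steiner vertices, which can be far smaller than $|R|$. They point to vertex weights as a much less understood case, already in planar graphs.

### New results

A unit disk graph is given as a set of points in the plane, adjacent when at distance at most 1. Let $|I|$ be the input size.

**Theorem 1.** Vertex-weighted Steiner tree has a deterministic $(1+\varepsilon)$-approximation algorithm running in time

- $f(h,\varepsilon)\,|I|^{O_h(1)}$ on $K_h$-minor-free graphs, and in particular on planar graphs;
- $f(\varepsilon)\,|I|^{O(1)}$ on unit disk graphs.

**Theorem 2 (light spanner).** In both classes, given a power of two $U\ge \mathrm{OPT}$, one can compute within the same time bound a set $Z\subseteq V$ with $w(Z)\le f(h,\varepsilon)\,U$ that contains a solution of weight at most $\mathrm{OPT}+\varepsilon U$. For unit disk graphs, $f$ depends only on $\varepsilon$.

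For minor-free graphs, the spanner and the deterministic EPTAS are new even for edge weights. The function $f$ is very large, and we do not optimize it.

### Outline

Theorem 1 follows from Theorem 2 by contraction decomposition, as in Klein's framework [15].

To build the spanner, we cluster the terminals at every scale and give each cluster boundedly many *landmarks* (Section 4). Optimal trees on these small sets of landmarks can replace any part of a solution that has boundedly many leaves (Section 6).

Vertex weights cause two difficulties. First, one heavy vertex may serve many clusters, so there can be too many clusters to pay for. Section 3 shows that all but an affordable family of them can be assumed to be served by a light set of *hubs*. Second, a heavy vertex of high degree prevents us from cutting a solution into small parts. Section 5 shows that, after enlarging the hub set, high degrees are needed only at hubs.

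## 2. Conventions and cited tools

Let $n=|V|$. The weight of a path includes its ends. Constants in $O(\cdot)$ depend only on $h$. The letter $f$ denotes a quantity depending only on $h$ and $\varepsilon$, which may change from line to line.

We assume that $\mathrm{OPT}\ge1$ and that $\varepsilon$ is small. We also assume that $n$ is large in terms of $h$ and $\varepsilon$, since otherwise brute force applies. It suffices to achieve error $O(\varepsilon)U$. Randomness is used only in counting arguments.

**(A) Density** (Mader; see [18]). There is an integer $d=d(h)$ such that every simple $K_h$-minor-free graph $F$ has at most $d|V(F)|$ edges.

**(B) Metric weak colouring** (Bourneuf and Pilipczuk [7], building on [9]). Given a $K_h$-minor-free graph with edge lengths, and $r>\eta>0$, one can compute in polynomial time a linearly ordered partition of its vertices such that:

- each part induces a connected subgraph of diameter at most $\eta$;
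- from each part, at most $\kappa_0(h,r/\eta)$ parts are weakly $r$-reachable.

Here $Y$ is *weakly $r$-reachable* from $X$ if some path of length at most $r$ from $X$ to $Y$ meets no part smaller than $Y$. Zero lengths are handled by a small perturbation.

**(C) Contraction decomposition** [1, 2]. Given $p$, one can partition $V$ in polynomial time into $V_1,\dots,V_p$ so that, for each $i$, the graph obtained by contracting the components of $G[V_i]$ has

- treewidth $O(p)$, if $G$ is $K_h$-minor-free;
- a tree decomposition whose bags are unions of $O(p)$ cliques, if $G$ is a unit disk graph.

**(D) Bounded expansion** [13, 18]. Suppose that, for all $j$, every graph $F$ that has a subdivision in $\Gamma$ with paths of at most $j$ edges satisfies $|E(F)|\le g(j)|V(F)|$. Given $q$, one can order $V(\Gamma)$ in polynomial time so that the number of vertices weakly $q$-reachable from any vertex is bounded in terms of $g$ and $q$. Here parts are single vertices and edges have length 1.

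We also use the Dreyfus–Wagner algorithm [12], which works with both vertex and edge weights, and standard algorithms for bounded treewidth.

For unit disk graphs we use a grid of half-open *squares* of side $1/2$, as in [4]. Each square induces a clique and has edges to at most 24 other squares. No vertex of a unit disk graph has six pairwise nonadjacent neighbours.

## 3. Moats and hubs

Let $\rho(v)$ be the minimum weight of a path from $R$ to $v$. A *scale* is a power of two in $[n^{-2},2U]$. A *moat of scale $\sigma$* is a component of $G[\{v:\rho(v)\le\sigma\}]$. Equal sets at different scales count as different moats. Every moat contains a terminal.

Order the moats by inclusion, breaking ties by scale. They form a forest, and incomparable moats are disjoint and nonadjacent.

A *guard* of a moat $M$ of scale $\sigma$ is a vertex $x\notin M$ adjacent to $M$ with $w(x)\ge\sigma/4$. It satisfies
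$$\sigma<\rho(x)\le 5w(x).\tag{1}$$
The scales at which a given $x$ can be a guard sum to at most $8w(x)$.

**Lemma 3.** For any solution $O$, the scales of the moats with no guard in $O$ sum to at most $4w(O)+4U$.

*Proof.* Moats containing all of $R$ contribute at most $4U$. Let $M$ be another moat with no guard in $O$, of scale $\sigma$. Follow a path of $G[O]$ from a terminal in $M$ to the first vertex $x\notin M$. Then $\rho(x)>\sigma$ and $w(x)<\sigma/4$.

Let $y$ be the last vertex before $x$ with $\rho(y)\le\sigma/2$. The vertices strictly between $y$ and $x$ weigh at least $\rho(x)-\rho(y)-w(x)>\sigma/4$. They lie in $M$ and have $\rho\in(\sigma/2,\sigma]$, so they are charged by no other moat. ∎

The aim of this section is the following.

**Proposition 4.** One can compute a family of *active* moats and a set $H_0$ of guards such that:

1. the scales of the active moats sum to at most $fU$, and $w(H_0)\le fU$;
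2. there is a solution $O$ of weight at most $\mathrm{OPT}+O(\varepsilon)U$ such that every inactive moat has a guard in $O\cap H_0$.

In a unit disk graph a vertex guards at most five moats of each scale. By Lemma 3, the scales of all moats then sum to $O(U)$. So we make every moat active and take $H_0=\emptyset$. In the rest of this section $G$ is $K_h$-minor-free.

### 3.1 Short, consistent lists of guards

**Lemma 5.** There are constants $c,C$ and a polynomial-time computable order on $V$ with the following properties. Let the *list* of a moat be the sequence of its first $c$ guards, or of all its guards if there are fewer. Then for every vertex $x$:

- (a) at most $C$ distinct prefixes of lists end in $x$;
- (b) at each scale, $x$ guards at most $C$ moats whose lists omit it.

*Proof.* Put $c=8d+1$. Fix a nonempty $W\subseteq V$. The *trace* of a moat is its set of guards in $W$. A moat is *big* if its trace has more than $c$ elements. We show that some $x\in W$

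- lies in $O(1)$ distinct traces of size at most $c$, and
- guards $O(1)$ big moats at each scale.

Starting from $W=V$, we put such an $x$ last in $W$ and recurse on $W-x$. This gives (a) and (b).

*A counting inequality.* Let $\mathcal F$ be a family of moats with $m$ minimal members. Let $j_{\mathcal F}(x)$ be the largest size of an antichain in $\mathcal F$ all of whose members are guarded by $x$. We claim that
$$\sum_{x\in W}j_{\mathcal F}(x)\le |W|+4d(|W|+m).\tag{2}$$

Grow the minimal members into $m$ disjoint connected *regions*. To do so, process the moats $M\in\mathcal F$ by increasing scale, each time extending the regions inside $M$ until they cover $M$. Every vertex of $M$ then lies in the region of a minimal member below or equal to $M$. Hence $x$ is adjacent to at least $j_{\mathcal F}(x)-1$ regions that do not contain it.

Keep each region independently with probability $1/2$ and contract it. Keep the vertices of $W$ lying outside the kept regions. The result is a minor on at most $|W|+m$ vertices. Each adjacency counted above becomes a distinct edge of it with probability at least $1/4$. Now (A) gives (2).

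*Big moats.* Let $\mathcal F$ be the family of big moats. Its minimal members form an antichain, so the left side of (2) is at least $cm$. Thus $m\le|W|$, and $\sum_x j_{\mathcal F}(x)=O(|W|)$. Moats of one scale form an antichain, so $x$ guards at most $j_{\mathcal F}(x)$ big moats at each scale.

*Small traces.* Now let $\mathcal F$ contain one moat for each distinct nonempty trace of size at most $c$.

We first show $m=O(|W|)$. Contract the minimal members and keep only their edges to their traces. This gives a bipartite minor in which $m$ vertices have distinct neighbourhoods in $W$. While one of these vertices has two nonadjacent neighbours, contract it into one of them. By (A) this happens at most $d|W|$ times. The remaining neighbourhoods are distinct cliques of a $2d$-degenerate graph, so there are at most $4^d|W|$ of them.

View $\mathcal F$ as a forest. Call a child–parent edge *bad* if some $x$ in the child's trace is missing from the parent's, and charge the edge to $x$. If the parent has scale $\sigma$, then $\rho(x)\le\sigma$ or $w(x)<\sigma/4$. Either way, $x$ guards no moat of scale at least $\sigma$. The children of the edges charged to $x$ therefore form an antichain. By (2) there are $O(|W|)$ bad edges.

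Partition the forest into $m$ vertical paths and cut them at the bad edges. Along each resulting path the traces strictly increase, so it has at most $c$ members. Hence $|\mathcal F|=O(|W|)$.

Both counts are thus $O(1)$ on average over $x\in W$, and so is their sum. ∎

### 3.2 Proof of Proposition 4

A *word* is a prefix of a list. The words form a tree rooted at the empty word. For a nonempty word $S$, let $x_S$ be its last vertex and let $\mu(S)=\min_{x\in S}w(x)$. Let $\operatorname{pen}(S)$ be the sum of the scales of the moats whose list is exactly $S$. Define, bottom-up,
$$b(S)=\operatorname{pen}(S)+\sum_{S'\text{ child of }S}\min\{w(x_{S'}),\,b(S')\}.$$

Let $O^*$ be an optimal solution. Give a word $S$ the *charge* $\operatorname{pen}(S)$ if it avoids $O^*$, the charge $w(x_S)$ if $x_S\in O^*$, and charge 0 otherwise. The first kind totals $O(U)$ by Lemmas 3 and 5(b). The second totals $O(U)$ by Lemma 5(a).

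If $S$ avoids $O^*$, then $b(S)$ is at most the total charge in the subtree of $S$. This follows by induction: for a child $S'$, bound the minimum by $w(x_{S'})$ if $x_{S'}\in O^*$, and by $b(S')$ otherwise. In particular $b(\emptyset)=O(U)$.

Call a nonempty word $S$ *forced* if $b(S)\ge\mu(S)/\varepsilon$ and no shorter nonempty prefix satisfies this inequality. Forced words have disjoint subtrees, so
$$\sum_{S\text{ forced},\ S\cap O^*=\emptyset}\mu(S)=O(\varepsilon)U.\tag{3}$$
A moat is *active* if its list has no forced prefix. Let $H_0$ consist of the vertices $x$ that occur in a forced word and satisfy
$$\sum_{S\text{ forced},\ x\in S}\mu(S)\ \ge\ \varepsilon w(x).$$
A lightest vertex of each forced word belongs to $H_0$.

*Part 1.* For a word $S$ with no forced prefix, let $F(S)$ be the sum of the scales of the active moats whose lists extend $S$, plus the sum of $\mu$ over the forced words extending $S$. We claim that $F(S)\le\varepsilon^{-(c-|S|)}b(S)$.

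Indeed, a forced child $S'$ contributes $\mu(S')\le\min\{w(x_{S'}),b(S')\}$. Any other child has $b(S')<w(x_{S'})/\varepsilon$, so $b(S')\le\varepsilon^{-1}\min\{w(x_{S'}),b(S')\}$, and induction applies. Hence $F(\emptyset)\le fU$. Also $w(H_0)\le(c/\varepsilon)F(\emptyset)$.

*Part 2.* For every forced word $S$ that avoids $O^*\cap H_0$, add to $O^*$ a lightest vertex of $S$, together with a lightest path from it to $R$. By (1) this costs at most $5\mu(S)$.

The words that avoid $O^*$ cost $O(\varepsilon)U$ by (3). Each of the others contains a vertex of $O^*\setminus H_0$, so together they cost at most $5\varepsilon w(O^*)$. The resulting solution contains a vertex of $H_0$ from every forced word. ∎

**From now on we fix this solution $O$**, which is used only in the analysis. We have $w(O)\le2U$. Put $A_0=R\cup(O\cap H_0)$. By shrinking $O$, we may assume that it is a minimal connected set containing $A_0$.

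## 4. Landmarks, sites and networks

Let $\delta\le1/8$ be a power of two depending only on $h$ and $\varepsilon$. Sections 5 and 6 use the definitions below with different values of $\delta$.

For a scale $\tau\ge1/n$, write $\sigma=\delta\tau$, which is also a scale. Set
$$w_\tau(v)=\begin{cases}0&\text{if }\rho(v)\le\sigma,\\ \min\{w(v),\tau\}&\text{otherwise.}\end{cases}$$
A path is *short* if its $w_\tau$-weight is at most $\sigma$. Every vertex $v$ of a short path has $w(v)\le\sigma$.

**Lemma 6 (landmarks).** There is $\kappa=\kappa(h,\delta)\ge2$ such that for each $\tau$ one can compute a linearly ordered partition of $V$ into *classes* with the following properties.

1. Distinct vertices of the same class are joined by a short path. In particular, a vertex with $w(v)>\sigma$ is alone in its class.
2. Let $\Lambda_\tau(v)$ be the set of classes that occur as the least class on a path from $v$ of $w_\tau$-weight at most $3\tau$. Then $|\Lambda_\tau(v)|\le\kappa$ for every vertex $v$ in the minor-free case, and for every terminal $v$ in the unit disk case.

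*Proof for minor-free graphs.* Apply (B) with edge lengths $w_\tau(u)+w_\tau(v)$, $\eta=\sigma$ and $r=6\tau$. ∎

The unit disk case is proved in Section 7. The sets $\Lambda_\tau(v)$ can be found by shortest path computations.

**Sites.** A *hub set* is a set $H\supseteq H_0$ with $w(H)\le fU$ and $\rho(x)\le5w(x)$ for all $x\in H$. By (1), $H_0$ is a hub set.

The set $\Sigma_\tau(H)$ of *sites* consists of one terminal from each active moat of scale $\sigma$, and all $x\in H$ with $\rho(x)>\sigma$. The scales below $\rho(x)$ sum to at most $10w(x)$, so Proposition 4 gives
$$\sum_\tau\tau\,|\Sigma_\tau(H)|\le fU.\tag{4}$$

**Anchors and links.** The *anchors* for $H$ are the vertices of $A=R\cup(O\cap H)$. At each scale $\tau$, every anchor $a$ has a *link*. This is a path from $a$ to a site $s(a)\in A$ on which every vertex, except possibly the last, has $\rho\le\sigma$.

To see this, take $s(a)=a$ if $\rho(a)>\sigma$. Otherwise $a$ lies in a moat of scale $\sigma$. Go through that moat to its chosen terminal if it is active, and to a guard in $O\cap H_0$ if it is not. Such a guard is a site by (1).

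**Networks.** A *network* is a connected graph $N$ whose nodes are copies of vertices of $G$, such that

- adjacent nodes are copies of equal or adjacent vertices, and
- each anchor has exactly one copy.

Its *cost* is the total weight of its non-anchor nodes. Its image in $G$ is a solution of weight at most $w(A)+\operatorname{cost}(N)$.

A *component* of $N$ is a connected component of $N-A$, together with its edges to anchors and those anchors. It is a *$k$-component* if it is a tree with at most $k$ leaves, all of them anchors.

We temporarily allow networks to contain *virtual edges*. A virtual edge of scale $\tau$ may join two nodes if $G$ has a walk between them whose inner non-anchor vertices have total $w_\tau$-weight at most $\sigma$. Such edges are removed by the classical bottleneck exchange.

**Lemma 7.** A virtual edge of scale $\tau$ can be deleted, or replaced by a path, so that the network stays connected. The inner nodes of the path are new non-anchor nodes of total weight at most $3\sigma$. Each end of the path is an anchor or an end of the virtual edge.

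*Proof.* At each inner vertex of the walk with $\rho\le\sigma$, insert a round trip to a nearest terminal. Cut the resulting walk at its anchors. The interior of each stretch consists of at most two halves of round trips, and of original vertices of total weight at most $\sigma$. So it weighs at most $3\sigma$.

If deleting the virtual edge disconnects the network, some stretch has its ends on different sides. Add a copy of that stretch. ∎

## 5. Reduction to bounded components

**Proposition 8.** One can compute a hub set $H$ and an integer $k\le f$ such that some network $N$ for $H$ has only $k$-components and satisfies
$$w(A)+\operatorname{cost}(N)\le \mathrm{OPT}+O(\varepsilon)U.$$

### Step 1: controlling degrees

We first find $H$ and a network that meets the cost bound and satisfies
$$\Delta(N):=\sum_{v\in V(N)\setminus A}\deg_N(v)\,w(v)\le fU.\tag{5}$$

In a unit disk graph, take $H=\emptyset$ and a depth-first search tree of $G[O]$. The children of a vertex are pairwise nonadjacent, so all degrees are at most 6.

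Now let $G$ be minor-free. Apply Section 4 with $\delta\le\varepsilon$, taking sites and links with respect to $H_0$.

If $1/n\le\tau\le w(x)/\kappa$, then $\{x\}$ is a class at scale $\tau$. Let $n_\tau(x)$ be the number of sites $s\in\Sigma_\tau(H_0)$ with $\{x\}\in\Lambda_\tau(s)$. Define
$$\operatorname{load}(x)=\sum_{1/n\le\tau\le w(x)/\kappa}\tau\,n_\tau(x),$$
$$H=H_0\cup\{x:\operatorname{load}(x)>w(x)\text{ and }\rho(x)\le5w(x)\}.$$
The total load is at most $\kappa\sum_\tau\tau|\Sigma_\tau(H_0)|\le fU$, so $H$ is a hub set. Let $A$ be its set of anchors.

Root a spanning tree of $G[O]$ at a terminal. By minimality of $O$, its leaves lie in $A_0$. Partition it into vertex-disjoint downward paths, called *legs*, each ending in a leaf. Each leg other than the root's *hangs* from the parent of its top vertex.

Fix $x\in O\setminus A$ with $w(x)>0$. Let $\theta$ be the largest power of two not exceeding $w(x)/\kappa$. Since $n$ is large, $\theta\ge1/n$. Call a leg hanging from $x$ *small* if it weighs at most $\theta$.

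Suppose $x$ has a small leg $P$. Its leaf $a$ has $\rho(a)\le5w(a)$, so $\rho(x)\le w(x)+5w(P)\le5w(x)$. Since $x\notin H$, it follows that
$$\operatorname{load}(x)\le w(x).\tag{6}$$

We detach most small legs from $x$ in rounds, one for each scale $\tau\in[1/n,\theta]$, in increasing order. The *pool* of round $\tau$ consists of the legs of weight at most $\tau$ that are still attached to $x$.

*Types.* Let $P$ be a leg in the pool, with leaf $a$. The walk that starts at $x$, follows $P$, and then follows the link of $a$ has $w_\tau$-weight at most $3\tau$. Its least class $X$ therefore lies in $\Lambda_\tau(x)\cap\Lambda_\tau(s(a))$. The *type* of $P$ is the site $s(a)$ if $X=\{x\}$, and the class $X$ otherwise. There are at most $n_\tau(x)+\kappa$ types.

*Claim. Two legs $P,P'$ of the same type can be joined by a virtual edge of scale $\tau$, each of whose ends is an anchor or has weight at most $\sigma$.*

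If the type is a site, join the two leaves, using their links as the walk.

If the type is a class, choose vertices $y,y'$ of that class, with $y$ on $P$ or its link and $y'$ on $P'$ or its link. Let $u=y$ if $y\in P$, and otherwise let $u$ be the leaf of $P$. Define $u'$ likewise. Walk from $u$ to $y$ along the link, then to $y'$ by a short path if $y\ne y'$, then to $u'$ along the other link. Link vertices are anchors or have $w_\tau=0$, so $uu'$ is a valid virtual edge.

Suppose $u=y$. If $y\neq y'$, then $y$ lies on a short path. If $y=y'$, then $y$ lies on the link of $P'$, because legs are disjoint. In both cases $y$ is an anchor or has weight at most $\sigma$. The same holds for $u'$, which proves the claim.

*The round.* For each type, list its legs as $P_1,\dots,P_j$. For $i\ge2$, delete the edge from $x$ to $P_i$ and add a virtual edge between $P_i$ and $P_{i-1}$. This preserves connectivity and leaves every leg intact. At most $n_\tau(x)+\kappa$ legs of the pool remain attached. By (6), the number of small legs remaining after the last round is at most $w(x)/\theta+\kappa\le3\kappa$.

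*Accounting.* A leg $P$ first enters the pool at a scale of at most $2w(P)+2/n$. Every other member of a pool survived the previous round. Hence
$$\sum_\tau\tau\,|\text{pool}_\tau|\ \le\sum_{P\text{ hanging from }x}\Big(2w(P)+\frac2n\Big)+2\operatorname{load}(x)+2\kappa\theta .$$
The last two terms total at most $4w(x)$. Summing over $x$, the scales of all virtual edges add up to $O(U)$.

Remove the virtual edges by Lemma 7. One of scale $\tau$ adds at most $3\delta\tau$ to the cost and at most $8\delta\tau$ to $\Delta$. So the cost grows by $O(\varepsilon)U$.

It remains to bound the contribution of the original edges to $\Delta$. A non-anchor $x$ of positive weight has at most two edges along its own leg or to its parent, and at most $3\kappa$ edges to small legs. An edge to any other hanging leg $P$ contributes $w(x)\le2\kappa w(P)$. Thus $\Delta(N)=O(\kappa)U$, which is (5).

### Step 2: cutting into bounded components

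We adapt the argument of Borchers and Du [5]. Pass to a spanning tree of the network and repeatedly delete non-anchor leaves. Root each component at one of its leaves. Replace each node with $j\ge3$ children by a chain of $j-1$ copies, each with two children. The non-anchor nodes now weigh at most $\Delta(N)$ in total.

A *branch node* is a node with two children, called left and right. Its *level* is the number of branch nodes above it in its component. For a branch node $v$, let $J_v$ be the path that starts at $v$, moves to the right child, and then follows left or only children to a leaf. Every non-anchor node lies on at most two such paths.

So for any $t$ there is a residue modulo $t$ such that the paths $J_v$, over branch nodes with level in that residue, have total cost at most $2\Delta(N)/t$. Select these branch nodes.

Cut at each selected $v$, so that $v$ is a leaf of the piece above it and the root of the piece below it. Extend the upper piece along a copy of $J_v$ to its anchor. Each piece is now a tree with at most $k=2^t+1$ leaves, all anchors.

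By induction from the bottom, the pieces at or below a selected node connect all anchors below it. So the pieces, glued only at anchors, form a network.

Finally, merge the chain copies again within each piece. A chain with $i$ selected nodes is paid for $i$ extra times, and the first nodes of the paths $J_v$ account for this. The total increase in cost is therefore at most $2\Delta(N)/t$. By (5), some $t\le f$ makes it at most $\varepsilon U$. This proves Proposition 8. ∎

## 6. The spanner

Fix $H$ and $k$ from Proposition 8. Apply Section 4 again, now with the hub set $H$ and with $\delta\le\varepsilon/(68k^3)$. Choose a *centre* in each class, and write $z(v)$ for the centre of the class of $v$.

For a scale $\tau\ge1$, obtain $G_\tau$ from $G$ by adding a *jump edge* of price $6\sigma$ between any two terminals that are joined by a short path. The *price* of a subgraph of $G_\tau$ is its $w$-weight plus the prices of its jump edges. We will use the following fact:
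$$\text{the ends of a short path are joined in }G_\tau\text{ at price at most }9\sigma.\tag{7}$$
This is clear if the path has no vertex with $\rho\le\sigma$. Otherwise, connect the first and last such vertices to nearest terminals, at price at most $2\sigma$. These terminals are equal or joined by a jump edge. The two outer portions of the path weigh at most $\sigma$ together.

For a nonempty $S\subseteq V$, let $Y_\tau(S)$ be a tree of minimum price in $G_\tau$ containing $S$.

**Construction.** Put $H$ and all vertices of weight zero into $Z$. Then consider every scale $\tau\ge1$, every site $s\in\Sigma_\tau(H)$, and every nonempty
$$S\subseteq\{s\}\cup\{\text{centres of the classes in }\Lambda_\tau(s)\}.$$
Add the vertices of $Y_\tau(S)$ to $Z$ if those outside $H$ weigh at most $2\tau$.

Since $|S|\le\kappa+1$, the trees can be computed within the time bound. By (4),
$$w(Z)\le w(H)+\sum_\tau 2^{\kappa+1}\cdot2\tau\,|\Sigma_\tau(H)|\le fU.$$

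**Lemma 9.** Let $K$ be a $k$-component of cost $\gamma\le2U$ in any network. Then $K$ can be replaced by components that use only vertices of $Z$ and cost at most $(1+\varepsilon)\gamma$ in total, together with some edges of $G$ between anchors. The result is a network, and the other components are unchanged.

*Proof.* We use induction on the integer $\gamma$. If $\gamma=0$, then $K$ already uses only vertices of $Z$. Otherwise choose the scale $\tau$ with $\tau/2<\gamma\le\tau$.

*Marking.* Attach to each leaf $a$ of $K$ a separate copy of its link. This gives an abstract tree $\hat K$ with at most $k$ leaves, all copies of sites. Every path in $\hat K$ has $w_\tau$-weight at most $3\tau$. Write $[u,v]$ for the path of $\hat K$ between $u$ and $v$.

Order the nodes of $\hat K$ by class, breaking ties arbitrarily. For every two leaves $s,s'$, possibly equal, *mark* the least node of $[s,s']$. At most $k^2$ nodes are marked, and each is the least node on its path to some leaf.

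Cutting at the marked nodes divides $\hat K$ into at most $k^2$ edge-disjoint *pieces*. The marked nodes of a piece are exactly its leaves, and there are at most $k$ of them.

*Claim. For each piece $Q$ there is a site $s$ such that $\Lambda_\tau(s)$ contains the classes of all marked nodes of $Q$.*

Let $q$ be the greatest marked node of $Q$, and let $s$ be a leaf such that $q$ is least on $[s,q]$. Let $p$ be another marked node of $Q$, and let $s'$ be a leaf such that $p$ is least on $[s',p]$. Let $y$ be the least node of $[q,p]$.

Suppose $y\ne p$. Then $y<p<q$, so $y$ is an inner node of $Q$ and lies on neither $[s,q]$ nor $[s',p]$. Hence $y$ lies on $[s,s']$ and is its least node. This makes $y$ marked, a contradiction.

So $p$ is least on $[s,q]\cup[q,p]$, which contains $[s,p]$. This proves the claim.

*Replacing one piece.* Define:

- $S_Q$, the set of centres $z(p)$ of the marked nodes $p$ of $Q$;
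- $B_Q$, the set of vertices of weight greater than $\sigma$ that have a marked copy in $Q$;
- $\gamma_Q$, the total weight of the unmarked inner nodes of $K$ that lie in $Q$.

Each vertex of $B_Q$ is alone in its class, so $B_Q\subseteq S_Q$. We claim that
$$\operatorname{price}(Y_\tau(S_Q))-w(B_Q)\le\gamma_Q+19k\sigma.\tag{8}$$

Start from the image of $Q$. On each link, the nodes of $Q$ with $\rho\le\sigma$, if any, form a short path. Replace it using (7), at total price at most $9k\sigma$. Join each marked $p$ with $z(p)\neq p$ to $z(p)$ using (7), for another $9k\sigma$. The marked nodes of weight at most $\sigma$ contribute at most $k\sigma$. Everything else is counted in $\gamma_Q+w(B_Q)$. The result is connected and contains $S_Q$, which proves (8).

Let $B=\bigcup_Q B_Q$. A link vertex of weight greater than $\sigma$ is an anchor, so every vertex of $B\setminus A$ comes from a marked inner node of $K$. Hence
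$$w(B\setminus A)+\sum_Q\gamma_Q\le\gamma.\tag{9}$$

Anchors of positive weight lie in $H$. By (8) and (9), the vertices of $Y_\tau(S_Q)$ outside $H$ therefore weigh at most $\gamma+19k\sigma\le2\tau$. Together with the claim, this shows that $Y_\tau(S_Q)$ was added to $Z$. By (7), so was $Y_\tau(\{s,z(s)\})$ for each leaf $s$ of $\hat K$ with $z(s)\ne s$.

*Assembling the pieces.* Let $Y$ be the union of all these trees. Pieces that meet share a centre, so $Y$ is connected. It contains $s(a)$ for every leaf $a$ of $K$. Each vertex of $B$ is paid for only once in the union. So by (8) and (9), the price of $Y$ excluding anchors is at most $\gamma+19k^3\sigma+9k\sigma$.

Replace $K$ by a copy of $Y$, treating its jump edges as virtual edges. For each leaf $a$ of $K$ with $a\ne s(a)$, also add a virtual edge from $a$ to $s(a)$. The network stays connected, and every virtual edge joins two anchors.

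Lemma 7 replaces each virtual edge by nothing, by an edge between anchors, or by a 2-component of cost at most $3\sigma<\gamma$. By induction, each such component can be replaced within $Z$ at cost at most $6\sigma$. For the jump edges this amount is already included in the price of $Y$. The total cost is therefore at most
$$\gamma+19k^3\sigma+9k\sigma+6k\sigma\ \le\ \gamma+34k^3\delta\tau\ \le\ (1+\varepsilon)\gamma.\qquad∎$$

**Proof of Theorem 2.** Apply Lemma 9 to each component of the network from Proposition 8. Since $A\subseteq Z$, the image of the final network is a solution inside $Z$. Its weight is at most $\mathrm{OPT}+O(\varepsilon)U$. ∎

## 7. Landmarks in unit disk graphs

We now prove Lemma 6 for unit disk graphs. Like [14], we pass through a planar graph with constant distortion. In this section all weights are $w_\tau$-weights. Put $\eta=\sigma/7$, and call a vertex *light* if it weighs at most $\eta$. Terminals are light.

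**A plane graph.** Form a set $V^*$ of light vertices as follows.

- From each square containing a light vertex, take a lightest one, called its *leader*.
- For each pair of squares joined by an edge with light ends, take the ends of such an edge of minimum total weight.

Each square contains at most 25 vertices of $V^*$. Draw a straight *segment* between every two equal or adjacent vertices of $V^*$. The union of the segments is a plane graph $\Pi$ whose vertices are the points of $V^*$ and the crossing points. Give each edge of $\Pi$ the length $w_\tau(u)+w_\tau(v)$, minimized over the segments $uv$ that contain it.

Each segment consists of $O(1)$ edges of $\Pi$. A disk of radius $D\ge1$ contains $O(D^2)$ vertices of $\Pi$. Say that a vertex of $\Pi$ is *near* a light vertex $v$ if it lies on a segment with an end in the square of $v$. We use two facts.

(i) If two segments meet, then some end of one is equal or adjacent to some end of the other. Indeed, each has an end within distance $1/2$ of the common point.

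(ii) A path of light vertices of weight at most $3\tau$ yields a path in $\Pi$ of length at most $r=O(\tau)$ between the leaders of its first and last squares. Every vertex of the new path is near a vertex of the old one. To see this, replace each edge between two squares by three segments: from the first leader to the chosen edge, along that edge, and on to the second leader.

Apply (B) to $\Pi$ with these $\eta$ and $r$. We obtain connected *parts* and a bound $\kappa_0$ depending only on $\delta$. They have a shortcut property like that of [9]:

(iii) For a path of length at most $r$ in $\Pi$, the parts of its two ends are joined by a sequence of fewer than $2^{\kappa_0}$ parts, all met by the path, in which consecutive parts are adjacent.

To prove (iii), pick the least part met by the path. Recurse on the subpaths before its first visit and after its last visit. From a part picked at depth $j$, all $j$ distinct parts on its branch of the recursion are weakly $r$-reachable. So the depth is at most $\kappa_0$.

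**A second order on the parts.** Let $D=3\tau/\eta+3$. Let $\Gamma$ be the graph on the parts in which two parts are adjacent if they contain vertices at Euclidean distance at most $D$. We show that $\Gamma$ satisfies the hypothesis of (D), with $g$ depending only on $\delta$.

Draw each part as the plane graph it induces. Draw each edge of $\Gamma$ as a straight *chord* of length at most $D$ between vertices of its two parts. A chord meets only $O(D^4)$ parts and other chords.

Suppose $F$ has a subdivision in $\Gamma$ with paths of at most $j$ edges. Draw each vertex of $F$ as its part, and each edge of $F$ as the union of the chords and inner parts of its path. The drawing of an edge $e$ meets the drawings of at most $b=O(jD^4)$ vertices and edges of $F$ other than $e$ and its ends.

Select each vertex and edge of $F$ independently with probability $1/2$. Retain $e$ if it and its ends are selected and none of those other objects is. The selected vertices and retained edges form a planar graph. Hence $2^{-b-3}|E(F)|\le3|V(F)|$, as required.

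Reorder the parts using (D), with $q=\lceil D\rceil2^{\kappa_0}$.

**The classes.** Assign each light vertex to the least part, in the new order, that contains a vertex near it. The vertices assigned to one part form a class, and these classes inherit the order. All other vertices are singleton classes, placed last.

For property 1, let $v,v'$ be assigned to the same part. A vertex near $v$ and a vertex near $v'$ are joined in $\Pi$ by a path of length at most $\eta$. Take the ends of the segments that define the lengths of its edges, the ends of the two segments that witness nearness, and $v,v'$. By (i) this set is connected in $G$. It weighs at most $\eta+4\eta+2\eta=\sigma$.

For property 2, consider a path of weight at most $3\tau$ from a terminal $v$. Its least class belongs to some part $X$ and is attained at a light vertex. End the path there. No part containing a vertex near a light vertex of the path is smaller than $X$.

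The path has at most $3\tau/\eta$ vertices that are not light. So it has fewer than $D$ maximal light subpaths, and the leaders on the two sides of each gap are within distance $D$. Apply (ii) and (iii) to each light subpath, concatenate the resulting sequences, and finish with one step to $X$.

This gives a walk of at most $q$ edges in $\Gamma$, from the part containing the leader of the square of $v$ to $X$. It visits no part smaller than $X$. By (D), the number of possible $X$ is bounded in terms of $\delta$. ∎

## 8. Proof of Theorem 1

Run the following for every power of two $U$ in $[1,2w(V)]$, and return the best solution found. The running time bounds hold for every $U$. For the analysis, take $\mathrm{OPT}\le U<2\,\mathrm{OPT}$. Compute $Z$ by Theorem 2, with $w(Z)\le f_0U$, and put $p=\lceil f_0/\varepsilon\rceil$.

### Minor-free graphs

Apply (C) to $G[Z]$ and take the lightest $V_i$, so that $w(V_i)\le\varepsilon U$. Contract each component of $G[V_i]$ to a vertex of weight zero, which is a terminal if the component contains one.

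The resulting graph has treewidth $O(p)$, so we can solve the instance exactly. Its optimum is at most $\mathrm{OPT}+\varepsilon U$. Undoing the contractions adds at most $\varepsilon U$.

### Unit disk graphs

We first reduce the number of candidates per square. Delete from $Z$ all vertices heavier than $2U$. In each square, divide the non-terminals of $Z$ into $O(\log(n/\varepsilon))$ *groups*. The bottom group holds the weights up to $\varepsilon U/n$, and within any other group the weights differ by a factor of at most 2. A vertex is *crowded* if its group has more than $p$ members.

Let $Z'\subseteq Z$ consist of:

- the terminals and the uncrowded non-terminals;
- for each pair of squares, the ends of a lightest edge of $G[Z]$ between them, if there is one;
- for each uncrowded non-terminal, a lightest neighbour in $Z$ in each square where it has one.

Each square contains $O(p\log(n/\varepsilon))$ non-terminals of $Z'$.

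Take the solution promised by Theorem 2, and choose one of its edges for each pair of squares that it joins. Since squares are cliques, the terminals and the ends of the chosen edges form a solution. This remains true if a chosen edge is exchanged for another edge between the same squares.

Consider a chosen edge $uv$ with a crowded end. Name its ends so that $w(u)\le w(v)$ and $v$ is not a terminal. If $v$ is crowded, exchange $uv$ for the lightest edge between the two squares. Otherwise $u$ is crowded, and we replace it by the lightest neighbour of $v$ in the same square.

Each exchange costs at most twice the weight of a crowded end, and each group is charged at most 24 times. The bottom groups therefore cost at most $48\varepsilon U$, and the others cost at most $96\,w(Z)/p\le96\varepsilon U$. So $Z'$ contains a solution of weight $\mathrm{OPT}+O(\varepsilon)U$ with at most 24 non-terminals per square.

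Apply (C) to $G[Z']$ and contract the components of the lightest $V_i$ as before. A *block* is either one contracted vertex or the set of uncontracted vertices of one square. Blocks are cliques. Contracted vertices are pairwise nonadjacent, so every clique meets $O(1)$ blocks. The graph obtained by contracting the blocks therefore has treewidth $O(p)$.

Run the standard connectivity dynamic program on a tree decomposition of this graph. For each block of a bag, a state records the chosen vertices, namely all its terminals and at most 24 others. It also records the partition of the used blocks into connected components. The number of states per bag is
$$\big(p\log(n/\varepsilon)\big)^{O(p)}\le f(\varepsilon)\,n.$$
Undoing the contractions gives a solution of weight $\mathrm{OPT}+O(\varepsilon)U$.

In both cases, rescaling $\varepsilon$ completes the proof. ∎

## References

1. S. Bandyapadhyay, W. Lochet, D. Lokshtanov, D. Marx, P. Misra, D. Neuen, S. Saurabh, P. Tale, J. Xue. Robust contraction decomposition for minor-free graphs and its applications. arXiv:2412.04145.
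2. S. Bandyapadhyay, W. Lochet, D. Lokshtanov, S. Saurabh, J. Xue. True contraction decomposition and almost ETH-tight bipartization for unit-disk graphs. SoCG 2022.
3. P. Berman, G. Yaroslavtsev. Primal-dual approximation algorithms for node-weighted network design in planar graphs. APPROX 2012.
4. S. Bhore, P. Carmi, S. Kolay, M. Zehavi. Parameterized study of Steiner tree on unit disk graphs. arXiv:2004.09220.
5. A. Borchers, D.-Z. Du. The $k$-Steiner ratio in graphs. SIAM J. Comput., 1997.
6. G. Borradaile, P. Klein, C. Mathieu. An $O(n\log n)$ approximation scheme for Steiner tree in planar graphs. ACM Trans. Algorithms, 2009.
7. R. Bourneuf, M. Pilipczuk. Bounding $\varepsilon$-scatter dimension via metric sparsity. SODA 2025; arXiv:2410.10191.
8. J. Byrka, M. Lewandowski, S. M. Meesum, J. Spoerhase, S. Uniyal. PTAS for Steiner tree on map graphs. LATIN 2020.
9. H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon, C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. SODA 2024.
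10. V. Cohen-Addad. Bypassing the surface embedding: approximation schemes for network design in minor-free graphs. STOC 2022.
11. E. Demaine, M. Hajiaghayi, P. Klein. Node-weighted Steiner tree and group Steiner tree in planar graphs. ICALP 2009.
12. S. Dreyfus, R. Wagner. The Steiner problem in graphs. Networks, 1971.
13. Z. Dvořák. Constant-factor approximation of the domination number in sparse graphs. European J. Combin., 2013.
14. S. Kisfaludi-Bak, D. Marx. Approximation schemes for Subset TSP and Steiner tree on geometric intersection graphs. arXiv:2603.26397.
15. P. Klein. A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. SIAM J. Comput., 2008.
16. H. Le. Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$. arXiv:2611.31072.
17. X. Li, X.-H. Xu, F. Zou, H. Du, P. Wan, Y. Wang, W. Wu. A PTAS for node-weighted Steiner tree in unit disk graphs. COCOA 2009.
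18. J. Nešetřil, P. Ossona de Mendez. *Sparsity: Graphs, Structures, and Algorithms.* Springer, 2012.
19. X. Xu, Y. Wang, H. Du, P.-J. Wan, F. Zou, X. Li, W. Wu. Approximations for node-weighted Steiner tree in unit disk graphs. Optim. Lett., 2010.
20. F. Zou, X. Li, D. Kim, W. Wu. Two constant approximation algorithms for node-weighted Steiner tree in unit disk graphs. COCOA 2008.
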